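\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\BDiff}{\mathrm{BDiff}}
\newcommand{\BdDiff}{\mathrm{BDiff}^{\delta}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\rO}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
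\newcommand{\hq}{/\!\!/}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}

\title{On invariants of foliated bundles with finite coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Milnor proved that the cohomology of the classifying space of a Lie group with finite coefficients injects into the cohomology of the group made discrete. Nariman asked whether diffeomorphism groups behave in the same way. We prove that they do, for every compact manifold and in every degree. This is one half of the analogue of the Friedlander--Milnor isomorphism conjecture for diffeomorphism groups. It follows that every smooth bundle with closed fiber and base is cobordant, in the unoriented sense, to a flat bundle. In oriented bordism we prove the same for bundles with a compact structure group whose maximal torus has no fixed point on the fiber, for instance for all linear odd-dimensional sphere bundles.
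\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a compact smooth manifold of dimension $n\geq 1$, and let $\Diff(M)$ be the topological group of smooth diffeomorphisms that are the identity near $\partial M$. We write $G^\delta$ for a group $G$ with the discrete topology. Flat, or foliated, $M$-bundles are classified by $\BdDiff(M)$, and forgetting the flat structure gives a map
\[
\eta\colon \BdDiff(M)\to \BDiff(M).
\]
The kernel of $\eta^*$ consists of the characteristic classes that obstruct flatness.

With rational coefficients this kernel depends on $M$. It is zero for the circle (Morita \cite{Mor84}), and Nariman \cite{Nar23} showed that no monomial in the Euler class and the Pontryagin classes $p_1,\dots,p_{m-1}$ of $\bS^{2m-1}$-bundles lies in it. On the other hand, by Bott's vanishing theorem \cite{Bot70}, it contains the classes $\kappa_i$, $i\geq 3$, of surface bundles (\cite{Mor87}) and the Pontryagin monomials of high degree of even-dimensional sphere bundles (\cite{Nar23}).

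For Lie groups such relations never hold with finite or integer coefficients. If $G$ has finitely many components, Milnor \cite{Mil83} proved that $H^*(\B G;A)\to H^*(\B G^\delta;A)$ is split injective for finite $A$ and injective for $A=\bZ$. The Friedlander--Milnor conjecture predicts an isomorphism for finite $A$. Nariman asked for the analogue of Milnor's theorem (\cite[Section 2]{Nar18a}).

\begin{quest}[Nariman]\label{Q}
Is $\eta^*\colon H^*(\BDiff(M);\bZ)\to H^*(\BdDiff(M);\bZ)$ injective for every $M$?
\end{quest}

Milnor's theorem gives a positive answer when $\Diff(M)$ is homotopy equivalent to a compact subgroup. Nariman gave one for punctured disks (\cite{Nar18b}), and in the stable range for surfaces and their higher-dimensional analogues (\cite{Nar17a,Nar17b}). Galatius and Randal-Williams \cite{GRW23} detected the topological Pontryagin classes of odd-dimensional sphere bundles on finite cyclic groups of diffeomorphisms. These arguments use finite subgroups of $\Diff(M)$, or a description of its homology by an iterated loop space. For a general manifold neither is available.

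Call a map \emph{$\bQ/\bZ$-acyclic} if its homotopy fibers have the $\bF_p$-homology of a point for every prime $p$. Such a map induces an isomorphism on homology and cohomology with coefficients in any local system of finite abelian groups. Our main theorem says that the universal $M$-bundle becomes flat after a base change of this kind.

\begin{thm}\label{main}
For every compact smooth manifold $M$ there is a space $Z$ with a map $Z\to\BdDiff(M)$ such that the composite
\[
Z\to\BdDiff(M)\xrightarrow{\eta}\BDiff(M)
\]
is $\bQ/\bZ$-acyclic. If $M$ is closed and connected, of dimension at least $3$, and has a volume form, the same holds for the group $\Diff_{\vol}(M)$ of volume-preserving diffeomorphisms.
\end{thm}

\begin{cor}\label{inj}
Let $M$ be a compact smooth manifold.
\begin{enumerate}[\rm(i)]
\item For every local system $A$ of finite abelian groups on $\BDiff(M)$, the map
\[
\eta^*\colon H^*(\BDiff(M);A)\to H^*(\BdDiff(M);A)
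\]
is split injective. For $A=\bF_p$ the splitting respects cup products and Steenrod operations.
\item A class in the kernel of $\eta^*$ on $H^k(\BDiff(M);\bZ)$ is divisible by every positive integer. This kernel is zero if $H_{k-1}(\BDiff(M);\bZ)$ is finitely generated.
\end{enumerate}
\end{cor}

So Question \ref{Q} has a positive answer in all degrees whenever $\BDiff(M)$ has homology of finite type. This includes compact orientable surfaces of any genus, disks of dimension other than $4,5,7$ (\cite{Kup19}), and closed manifolds of even dimension at least $6$ with finite fundamental group (\cite{BKK24}). For non-compact manifolds the integral statement can fail without a finiteness hypothesis; see Proposition \ref{counter}.

\begin{rem}
By base change, Theorem \ref{main} and Corollary \ref{inj} also hold for any union of components of $\Diff(M)$ that is a subgroup, such as the orientation-preserving subgroup. We do not prove the other half of the isomorphism conjecture, that $\eta^*$ is surjective with finite coefficients.
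\end{rem}

\subsection*{Flat representatives of bordism classes}
Two $M$-bundles over closed manifolds $B_0$ and $B_1$ are \emph{cobordant} if they extend to an $M$-bundle over a compact manifold with boundary $B_0\sqcup B_1$. In the oriented version the bases and the bordism are oriented. In \cite{Nar23}, Nariman proved that principal bundles of connected Lie groups, and bundles associated with a free torus action on the fiber, are cobordant to flat bundles in the oriented sense. Without orientations no hypothesis is needed.

\begin{thm}\label{unor}
Let $E\to B$ be a smooth bundle with closed fiber $M$ over a closed manifold $B$.
\begin{enumerate}[\rm(i)]
\item There is a closed manifold $B_1$ and a map $f\colon B_1\to B$, bordant to $\mathrm{id}_B$ in unoriented bordism, such that $f^*E$ admits a flat structure. In particular, $E$ is cobordant to a flat bundle.
\item If $B$ is oriented and the class of $E$ in $\Omega^{\SO}_*(\BDiff(M))$ has finite order, then $E$ is cobordant to a flat bundle in the oriented sense.
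\end{enumerate}
\end{thm}

The construction behind Theorem \ref{main} also turns rational constructions of flat bundles into integral ones. This lets us treat compact group actions that are far from free.

\begin{thm}\label{K}
Let a compact Lie group $K$ act smoothly on a closed manifold $M$, and suppose that a maximal torus of $K$ has no fixed point. Then every $M$-bundle with structure group $K$ over a closed oriented manifold is cobordant, in the oriented sense and through bundles with structure group $K$, to a bundle that is flat as a smooth $M$-bundle.
\end{thm}

For $K=\rO(2m)$, this says that the sphere bundle of every vector bundle of even rank is cobordant to a flat bundle. By Hatcher's theorem \cite{Hat83}, this covers all smooth $\bS^3$-bundles. Thus flat odd-dimensional sphere bundles realize all the characteristic numbers that vector bundles do, without passing to a multiple. Rationally this contains the non-vanishing theorem of \cite{Nar23} and Prigge's injectivity theorem for $\bS^3$ (\cite{Pri}).

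\subsection*{The difference between finite and rational coefficients}
Bott's theorem shows that Theorem \ref{K} is sharp for transitive actions.

\begin{thm}\label{homog}
Let $M=K/H$ be a homogeneous space of positive dimension of a compact connected Lie group. Then all $M$-bundles with structure group $K$ over closed oriented manifolds are cobordant to flat bundles in the oriented sense if and only if $\chi(M)=0$.
\end{thm}

A class that vanishes rationally on flat bundles must still survive modulo every prime. It does so by creating divisible torsion one degree lower.

\begin{cor}\label{torsion}
Suppose that $H_k(\BDiff(M);\bZ)$ is finitely generated and that the kernel of $\eta^*$ on $H^k(\BDiff(M);\bQ)$ has dimension $r$. Then $H_{k-1}(\BdDiff(M);\bZ)$ contains a subgroup isomorphic to $(\bQ/\bZ)^r$.
\end{cor}

\begin{rem}
Unlike Theorem \ref{main}, Theorem \ref{K} has no volume-preserving version. A volume form preserved by the holonomy extends to a closed form on the total space with non-zero fiber integral. For an oriented sphere bundle, the Gysin sequence then forces the rational Euler class to vanish. So the volume-preserving variant mentioned in the introduction of \cite{Nar23} does not hold for the Euler class.
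\end{rem}

\subsection*{The method}
As in \cite{Nar23}, we use the Mather--Thurston theorem to replace flat structures by lifts of the vertical tangent bundle along $\nu\colon\B\Gamma_n\to\B\rO(n)$. Bott and Heitsch \cite{BH72} showed that Bott's vanishing theorem fails integrally, and Milnor's transfer argument splits $\nu$ stably at each prime. A stable splitting, however, says nothing about spaces of lifts.

We construct an actual section of the fiberwise $p$-completion of $\nu$. It comes from the decomposition of $\B\rO(n)$ due to Jackowski, McClure and Oliver \cite{JMO92}, whose indexing category is discrete. Related discrete models for classifying spaces are due to Friedlander and Mislin \cite{FM86} and to Broto, Levi and Oliver \cite{BLO07}. From these sections we build a tangential structure that maps to $\B\Gamma_n$ and whose fiber is a rational space. The space $Z$ is obtained from its moduli space.

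\section{The equivariant Mather--Thurston theorem}

Let $\gamma_n$ be the universal vector bundle over $\B\rO(n)$, and let $\theta\colon X\to\B\rO(n)$ be a fibration. A \emph{$\theta$-structure} on a vector bundle $V$ of rank $n$ is a fiberwise linear isomorphism $V\to\theta^*\gamma_n$. The space of these is weakly equivalent to the space of lifts to $X$ of a classifying map of $V$.

Given a $\theta$-structure $\ell$ on $TM$, let $\Bun(TM,\theta^*\gamma_n)$ be the space of $\theta$-structures that agree with $\ell$ over $\partial M$. The group $\Diff(M)$ acts on it through derivatives. The homotopy quotient classifies $M$-bundles with a $\theta$-structure on the vertical tangent bundle that is standard on the boundary.

Let $\Gamma_n$ be the \'etale groupoid of germs of smooth diffeomorphisms of $\bR^n$, and let $\nu\colon\B\Gamma_n\to\B\rO(n)$ classify the normal bundle. We take $\nu$ to be a fibration. The foliation of $M$ by points gives a $\nu$-structure $\ell_0$ on $TM$, which we use as the boundary condition. The foliation of a flat bundle gives a $\nu$-structure on its vertical tangent bundle. This defines a map over $\BDiff(M)$,
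\[
\beta\colon\BdDiff(M)\to\Bun(TM,\nu^*\gamma_n)\hq\Diff(M).
\]
Recall that a map is \emph{acyclic} if its homotopy fibers have the integral homology of a point.

\begin{thm}[Mather, Thurston]\label{MT}
The fiber of $\nu$ is $(n+1)$-connected, and $\beta$ is acyclic.
\end{thm}

The original theorem (\cite{Mat73,Thu74}; see also \cite{McD80,Mei21}) gives the connectivity, and says that the map induced by $\beta$ on homotopy fibers over $\BDiff(M)$ is a homology isomorphism. The target of that map is $\Bun(TM,\nu^*\gamma_n)$, which is simply connected by the connectivity statement. So that map is acyclic, and it has the same homotopy fibers as $\beta$. This formulation is due to Nariman (\cite[Section 5.1]{Nar17a}, \cite[Section 2]{Nar23}).

For the groupoid $\Gamma_n^{\vol}$ of volume-preserving germs, the normal bundle is classified by a map $\nu$ to $\B\mathrm{SL}_n(\bR)\simeq\B\SO(n)$, and bundle maps are required to preserve fiberwise volume. We use the following results (\cite{Hae71,McD82}; for the equivariant form see \cite[Section 2.2]{Nar16} and \cite[Section 2]{Nar23}).

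\begin{thm}[Haefliger, McDuff]\label{McD}
Let $n\geq3$. The fiber of $\nu\colon\B\Gamma_n^{\vol}\to\B\SO(n)$ is $(n-1)$-connected, with $\pi_n\cong\bR$ and $\pi_{n+1}=0$. For a closed connected $n$-manifold $M$ with a volume form, the map
\[
\beta\colon\BdDiff_{\vol}(M)\to\cS\hq\Diff_{\vol}(M)
\]
is acyclic, where $\cS\subset\Bun(TM,\nu^*\gamma_n)$ is the component of $\ell_0$.
\end{thm}

To treat both cases at once, let $(\cD,G,Y)$ stand for
\[
(\Diff(M),\rO(n),\B\Gamma_n)\qquad\text{or}\qquad(\Diff_{\vol}(M),\SO(n),\B\Gamma_n^{\vol}).
\]
Let $F$ be the fiber of $\nu\colon Y\to\B G$, and let $\cS$ be the component of $\ell_0$ in $\Bun(TM,\nu^*\gamma_n)$. We need only three properties.
\begin{enumerate}[(P1)]
\item $F$ is simply connected and $(n-1)$-connected, and $\pi_jF$ is uniquely divisible for $j\leq n+1$.
\item The map $\B G^\delta\to\B G$ lifts to $Y$.
\item $\cS$ is $\cD$-invariant, and $\beta\colon\B\cD^\delta\to\cS\hq\cD$ is an acyclic map over $\B\cD$.
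\end{enumerate}
The lift in (P2) is induced by sending an orthogonal transformation to its germ at the origin.

\section{A section of Haefliger's fibration after completion}

Fix a prime $p$. A closed subgroup $P$ of a compact Lie group $G$ is \emph{$p$-toral} if its identity component is a torus and $\pi_0P$ is a $p$-group. It is \emph{$p$-stubborn} if, in addition, $N_G(P)/P$ is finite and has no non-trivial normal $p$-subgroup. Let $\cR_p(G)$ be the category of $G$-orbits with $p$-stubborn isotropy groups and $G$-maps between them.

\begin{thm}[{\cite[Theorem 1.4 and Proposition 1.6]{JMO92}}]\label{JMO}
For every compact Lie group $G$, the category $\cR_p(G)$ has finitely many isomorphism classes of objects and finite morphism sets, and the map
\[
\hocolim_{O\in\cR_p(G)}\E G\times_GO\to\B G
\]
induces an isomorphism on $\bF_p$-homology.
\end{thm}

From now on $G$ is $\rO(n)$ or $\SO(n)$, and $\pi=\pi_0G=\pi_1\B G$.

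\begin{prop}\label{W}
There is a space $W$ with a map $W\to\B G^\delta$ such that the composite $W\to\B G$ induces an isomorphism on homology with coefficients in the local system $\bF_p[\pi]$.
\end{prop}

\begin{proof}
Let $W'$ be the homotopy colimit in Theorem \ref{JMO}. We first check that $W'\to\B G$ is an isomorphism on homology with coefficients in $\bF_p[\pi]$. Only $G=\rO(n)$ needs an argument. If $p=2$, then $\bF_2[\pi]$ is an extension of two trivial modules, and the five lemma applies.

Let $p$ be odd. Every $p$-toral subgroup $P$ of $\rO(n)$ lies in $\SO(n)$. The group $N_{\SO(n)}(P)/P$ has index at most $2$ in $N_{\rO(n)}(P)/P$. So one is finite if and only if the other is, and then they have the same largest normal $p$-subgroup. Hence $\rO(n)$ and $\SO(n)$ have the same $p$-stubborn subgroups. The double cover of $W'$ pulled back from $\B\SO(n)\to\B\rO(n)$ is the homotopy colimit of the spaces $\E\rO(n)\times_{\SO(n)}C$, taken over the category of pairs $(O,C)$ with $O\in\cR_p(\rO(n))$ and $C$ a component of $O$. Since $O=\rO(n)\times_{\SO(n)}C$, the functor $(O,C)\mapsto C$ is an equivalence from this category to $\cR_p(\SO(n))$. Theorem \ref{JMO} for $\SO(n)$ now gives the assertion.

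Since the morphism spaces of $\cR_p(G)$ are finite, they are discrete. So we may replace each orbit $O$ by its underlying $G^\delta$-set $O^\delta$ without changing the indexing category. Put
\[
W=\hocolim_{O\in\cR_p(G)}\E G^\delta\times_{G^\delta}O^\delta .
\]
This space maps to $\B G^\delta$ and to $W'$, and the two resulting maps to $\B G$ agree.

For $O=G/P$, the map on the corresponding terms is $\B P^\delta\to\B P$. Its homotopy fiber is that of $\B T^\delta\to\B T$, where $T$ is the identity component of $P$. This fiber is $K(\mathfrak t,1)$, where $\mathfrak t$ is the Lie algebra of $T$ regarded as a discrete group. As $\mathfrak t$ is uniquely divisible, the fiber has the $\bF_p$-homology of a point. So the map on each term is an isomorphism on homology with coefficients in $\bF_p[\pi]$. The same then holds for $W\to W'$.
\end{proof}

We recall some facts on completion from \cite{BK72}. A simply connected space $F$ has a $p$-completion $F\to F_p^\wedge$. It is simply connected, and there are exact sequences
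\begin{equation}\label{ext}
0\to\Ext(\bZ/p^\infty,\pi_jF)\to\pi_jF_p^\wedge\to\Hom(\bZ/p^\infty,\pi_{j-1}F)\to0 .
\end{equation}
Each group $A=\pi_jF_p^\wedge$ satisfies $\Hom(\bZ[1/p],A)=\Ext(\bZ[1/p],A)=0$ (\cite[VI.3 and VI.5]{BK72}). Completion can be applied fiberwise (\cite[I.8]{BK72}). This gives a fibration $Y_p\to\B G$ with fiber $F_p^\wedge$, and a map $Y\to Y_p$ over $\B G$. None of this requires $F$ to be of finite type.

\begin{lem}\label{section}
The fibration $Y_p\to\B G$ has a section.
\end{lem}

\begin{proof}
Regard $W\to\B G$ as an inclusion of CW complexes. Since it factors through $\B G^\delta$, property (P2) gives a section of $Y_p$ over $W$. The obstructions to extending it lie in the groups
\[
H^{j+1}(\B G,W;A),\qquad A=\pi_jF_p^\wedge,
\]
where $A$ is a $\bZ[\pi]$-module. We show that all these groups vanish.

Let $C$ be the cellular chain complex of the universal cover of $\B G$ relative to the preimage of $W$. It is a non-negatively graded complex of free $\bZ[\pi]$-modules, and $C/p$ is acyclic by Proposition \ref{W}. So multiplication by $p$ is a quasi-isomorphism of $C$, and hence so is $C\to C\otimes\bZ[1/p]$. Therefore
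\begin{align*}
\Hom_{\bZ[\pi]}(C,A)&\simeq\RHom_{\bZ[\pi]}\bigl(C\otimes\bZ[1/p],A\bigr)\\
&\simeq\RHom_{\bZ[\pi]}\bigl(C,\RHom_\bZ(\bZ[1/p],A)\bigr)\simeq0 .\qedhere
\end{align*}
\end{proof}

We now combine the sections for all primes.

\begin{prop}\label{X}
There is a fibration $u\colon X\to Y$ with $n$-connected fibers such that the fiber $F'$ of $\theta=\nu\circ u\colon X\to\B G$ has the following properties.
\begin{enumerate}[\rm(i)]
\item $F'$ is simply connected, and its homotopy groups are $\bQ$-vector spaces.
\item $\pi_jF'\cong\pi_jF$ for $j\leq n$.
\end{enumerate}
In particular, $F'$ is $(n-1)$-connected, and it is $n$-connected when $Y=\B\Gamma_n$.
\end{prop}

\begin{proof}
Let $\widehat Y$ be the fiber product over $\B G$ of all the $Y_p$. Its fiber is $\widehat F=\prod_pF_p^\wedge$, and by Lemma \ref{section} it has a section $s$. Let $X$ be the space of pairs $(y,\omega)$, where $y\in Y$ and $\omega$ is a path in a fiber of $\widehat Y$ from the image of $y$ to $s(\nu(y))$. Let $u$ be the projection to $Y$, made into a fibration. Its fibers are equivalent to $\Omega\widehat F$, and $F'$ is the homotopy fiber of $F\to\widehat F$.

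By (P1) and \eqref{ext}, the space $\widehat F$ is $(n+1)$-connected. So the fibers of $u$ are $n$-connected, and (ii) follows from the exact homotopy sequence. Since $n\geq1$ and $F$ is simply connected, $F'$ is simply connected.

By the arithmetic square theorem \cite{DDK77}, $F$ is the homotopy pullback of
\[
F_\bQ\longrightarrow(\widehat F)_\bQ\longleftarrow\widehat F .
\]
So $F'$ is also the homotopy fiber of the map $F_\bQ\to(\widehat F)_\bQ$ of simply connected rational spaces. Its homotopy groups are therefore $\bQ$-vector spaces.
\end{proof}

\section{Characteristic classes with finite coefficients}

In this section we prove Theorem \ref{main} and its two corollaries.

\begin{lem}\label{sections}
Let $Q\to M$ be a fibration over a compact $n$-manifold. Suppose that its fibers are simply connected and $(n-1)$-connected, and that their homotopy groups are $\bQ$-vector spaces. Then each path component of the space of sections with prescribed values on $\partial M$ has the $\bF_p$-homology of a point, for every prime $p$.
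\end{lem}

\begin{proof}
Fix a section $\sigma$, and let $\Sigma$ be its component. Let $Q_j\to M$ be the $j$-th fiberwise Postnikov stage. Let $\Sigma_j$ be the component of the image of $\sigma$ in the space of sections of $Q_j$ with the induced boundary values. The connectivity of $\Sigma\to\Sigma_j$ tends to infinity with $j$, so it suffices to treat each $\Sigma_j$.

Let $A_j$ be the local system of $j$-th homotopy groups of the fibers of $Q$. The map from sections of $Q_j$ to sections of $Q_{j-1}$ has a fiber $L_j$ over the image of $\sigma$. This is a space of sections of a $K(A_j,j)$-fibration that has a distinguished section. So $L_j$ is weakly equivalent to a topological abelian group, and
\[
\pi_iL_j=H^{j-i}(M,\partial M;A_j).
\]
These groups are $\bQ$-vector spaces, so each component of $L_j$ has the $\bF_p$-homology of a point.

The space $\Sigma_n$ is a component of $L_n$, because $Q_{n-1}\to M$ is a weak equivalence. For $j>n$ the space $L_j$ is connected, so there is a fibration sequence $L_j\to\Sigma_j\to\Sigma_{j-1}$. The lemma follows by induction from the Serre spectral sequence.
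\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $u$ and $\theta$ be as in Proposition \ref{X}. Since the fibers of $u$ are $n$-connected, $\ell_0$ lifts to a $\theta$-structure on $TM$. We use this lift as the boundary condition for $\theta$-structures. Composition with $u$ gives a $\cD$-equivariant map
\[
u_*\colon\Bun(TM,\theta^*\gamma_n)\to\Bun(TM,\nu^*\gamma_n).
\]
Its homotopy fibers are spaces of sections, relative to $\partial M$, of fibrations over $M$ with $n$-connected fibers. They are therefore non-empty and connected. So $\cS'=u_*^{-1}(\cS)$ is a single path component, and it is $\cD$-invariant by (P3).

Up to weak equivalence, $\cS'$ is a component of a space of sections of a fibration over $M$ with fiber $F'$. By Lemma \ref{sections}, it has the $\bF_p$-homology of a point for every $p$. In other words,
\begin{equation}\label{S'}
\cS'\hq\cD\to\B\cD\quad\text{is $\bQ/\bZ$-acyclic.}
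\end{equation}

Define $Z$ by the homotopy pullback square
\[
\begin{array}{ccc}
Z&\longrightarrow&\B\cD^\delta\\[2pt]
\big\downarrow&&\big\downarrow{\scriptstyle\beta}\\[2pt]
\cS'\hq\cD&\xrightarrow{\ u_*\ }&\cS\hq\cD
\end{array}
\]
of spaces over $\B\cD$. The left vertical map is acyclic, because $\beta$ is. So the homotopy fiber of $Z\to\B\cD$ maps to $\cS'$ by an acyclic map, and it too has the $\bF_p$-homology of a point for every $p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{inj}]
By the Serre spectral sequence, the composite
\[
H^*(\BDiff(M);A)\xrightarrow{\eta^*}H^*(\BdDiff(M);A)\to H^*(Z;A)
\]
is an isomorphism. Both arrows are induced by maps of spaces, which proves (i).

If an integral class $x$ satisfies $\eta^*x=0$, then by (i) its reduction modulo $m$ vanishes for every $m$. So $x$ is divisible by every $m$. If $H_{k-1}=H_{k-1}(\BDiff(M);\bZ)$ is finitely generated, then $H^k(\BDiff(M);\bZ)$ is the direct sum of $\Hom(H_k,\bZ)$ and the finite group $\Ext(H_{k-1},\bZ)$. Neither summand has a non-zero element divisible by every $m$.
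\end{proof}

\begin{rem}
Let $M$ be non-compact, and let $\Diff_c(M)$ be the group of diffeomorphisms with compact support in the interior, with the direct limit topology. Exhausting $M$ by compact submanifolds shows that $\eta$ is surjective on homology with coefficients in $\bZ/m$. By duality it is injective on cohomology with these coefficients. So Corollary \ref{inj}(ii) holds for $\Diff_c(M)$ as well.
\end{rem}

\begin{proof}[Proof of Corollary \ref{torsion}]
Put $L=H_k(\BDiff(M);\bZ)$ and consider the natural map
\[
j\colon L\to V=H_k(\BDiff(M),\BdDiff(M);\bZ).
\]
Its image is the cokernel of $\eta_*$, which has rank $r$. The quotient $V/j(L)$ is a subgroup of $H_{k-1}(\BdDiff(M);\bZ)$.

The map $j$ factors through $H_k(\BDiff(M),Z;\bZ)$, which is a $\bQ$-vector space by Theorem \ref{main}. So $j$ extends to a map $L\otimes\bQ\to V$. Let $D$ be the image of this extension. Then $D/j(L)$ is a divisible torsion group, and it maps onto $D/(j(L)+D_{\mathrm{tors}})\cong(\bQ/\bZ)^r$. Hence it has at least $r$ summands $\bZ/p^\infty$ for each prime $p$.
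\end{proof}

\section{Flat bundles up to bordism}

We write $\mathfrak N_*$ for unoriented bordism.

\begin{lem}\label{bord}
Let $g\colon A\to B$ be $\bQ/\bZ$-acyclic. Then $g$ induces an isomorphism on $\mathfrak N_*$, and the cokernel of $g_*\colon\Omega^{\SO}_*(A)\to\Omega^{\SO}_*(B)$ is torsion-free. If $g$ is also surjective on rational homology, then this cokernel is zero.
\end{lem}

\begin{proof}
The relative homology of $g$ with finite coefficients vanishes. By the Atiyah--Hirzebruch spectral sequence, so do its relative unoriented bordism and its relative oriented bordism with coefficients in $\bZ/p$, for every $p$. Thus $\Omega^{\SO}_*(B,A)$ is uniquely divisible, and it contains the cokernel of $g_*$. For the last assertion, the natural isomorphism $\Omega^{\SO}_*(-)\otimes\bQ\cong H_*(-;\bQ)\otimes\Omega^{\SO}_*$ shows that the cokernel is also a torsion group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unor}]
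Let $Z_B\to B$ be the homotopy pullback of $Z\to\BDiff(M)$ along the classifying map of $E$. It is $\bQ/\bZ$-acyclic. By Lemma \ref{bord}, the class of $\mathrm{id}_B$ in $\mathfrak N_*(B)$ is represented by a composite $f\colon B_1\to Z_B\to B$, which we may deform to a smooth map. The classifying map of $f^*E$ lifts to $Z$ up to homotopy, and hence to $\BdDiff(M)$. This proves (i).

For (ii), the cokernel of $\Omega^{\SO}_*(Z)\to\Omega^{\SO}_*(\BDiff(M))$ is torsion-free. So every class of finite order comes from $Z$, and hence from $\BdDiff(M)$.
\end{proof}

The next proof adapts the argument of \cite{Nar23}, where a lift is constructed on the quotient by a free torus action. The fiber $F'$ is rational, so finite isotropy groups do no harm.

\begin{proof}[Proof of Theorem \ref{K}]
We work with $Y=\B\Gamma_n$. Then $F'$ is $n$-connected, so $\cS'$ is all of $\Bun(TM,\theta^*\gamma_n)$. We first show that $\cS'\hq K\to\B K$ is surjective on rational homology.

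Let $T\subset K$ be a maximal torus. It has finitely many isotropy groups on $M$, and each has a Lie algebra strictly smaller than that of $T$. Call a homomorphism $\lambda\colon S^1\to T$ \emph{generic} if its derivative lies in none of these subalgebras. A generic circle acts on $M$ with finite isotropy groups.

The ring $H^*(\B K;\bQ)$ injects into $H^*(\B T;\bQ)$, the ring of rational polynomial functions on the lattice $\Hom(S^1,T)$. A homogeneous polynomial $P$ of degree $d$ pulls back along $\B\lambda$ to $P(\lambda)c^d$, where $c$ generates $H^2(\B S^1;\bZ)$. The generic $\lambda$ form the complement of finitely many sublattices of smaller rank, so a polynomial that vanishes on all of them is zero. Dually, $H_*(\B K;\bQ)$ is spanned by the images of $H_*(\B S^1;\bQ)$ under generic $\lambda$. It is therefore enough to find a section of $\cS'\hq S^1\to\B S^1$ for each generic circle.

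Such a section is the same as a $\theta$-structure on the vertical tangent bundle of $M\hq S^1\to\B S^1$. The obstructions to its existence lie in the groups
\[
H^{j+1}(M\hq S^1;\pi_jF'),\qquad j\geq n+1,
\]
whose coefficients are local systems of $\bQ$-vector spaces. By \cite{Ill83}, $M$ is a finite $S^1$-CW complex. Its cells have the form $S^1/C\times D^i$, with $C$ finite and $i\leq n-1$. So $M\hq S^1$ is built from the pieces $\B C\times D^i$. A finite group has no higher cohomology with coefficients in a rational representation. Hence the cohomology of $M\hq S^1$ with such local coefficients vanishes above degree $n-1$, and all obstructions are zero.

By \eqref{S'} and Lemma \ref{bord}, the map $\Omega^{\SO}_*(\cS'\hq K)\to\Omega^{\SO}_*(\B K)$ is surjective. Let $Z_K$ be the homotopy pullback of $Z$ to $\B K$. The map $Z_K\to\cS'\hq K$ is acyclic, so it induces an isomorphism on bordism. Thus every class in $\Omega^{\SO}_*(\B K)$ is represented by a map that lifts to $Z_K$. The associated $M$-bundle is classified by a map that lifts to $\BdDiff(M)$, so it is flat.
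\end{proof}

\section{Homogeneous spaces and the Bott vanishing theorem}

Bott's theorem \cite{Bot70} says that the rational Pontryagin ring of the normal bundle of a smooth foliation of codimension $n$ vanishes above degree $2n$.

Let $E\to B$ be a bundle with closed fiber $M$. Let $q\colon\widetilde E\to B$ be the bundle whose fibers are the orientation double covers of the fibers of $E$. Its vertical tangent bundle $T_q$ is canonically oriented. Integration along the fiber gives characteristic classes
\[
a_k=q_!\bigl(e(T_q)\,p_1(T_q)^k\bigr)\in H^{4k}(\BDiff(M);\bZ).
\]
If $E$ is flat, then $T_q$ is the normal bundle of a foliation of codimension $n$. Since rational homology is spanned by the images of closed oriented manifolds, we get
\begin{equation}\label{bott}
\eta^*a_k=0\ \text{ in }H^{4k}(\BdDiff(M);\bQ)\qquad\text{for }4k>2n .
\end{equation}

\begin{proof}[Proof of Theorem \ref{homog}]
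Let $T\subset K$ be a maximal torus. Its fixed set $M^T$ is finite, and $\chi(M)=\chi(M^T)$ is the number of its points. If $\chi(M)=0$, Theorem \ref{K} applies.

Suppose that $\chi(M)\neq0$, and choose a circle in $T$ with the same fixed set as $T$. It acts on the orientation double cover $\widetilde M$ with a non-empty finite fixed set. Let $w_i(x)$ be its weights at a fixed point $x$, all of which are non-zero. By the localization formula \cite{AB84}, the class $a_k$ pulls back to
\[
\sum_{x\in\widetilde M^{S^1}}\Bigl(\sum_iw_i(x)^2\Bigr)^k c^{2k}\in H^{4k}(\B S^1;\bQ),
\]
which is non-zero. So the associated $M$-bundle over $\mathbb{CP}^{2k}$ has a non-zero characteristic number $a_k$. For $4k>2n$, \eqref{bott} shows that it is not cobordant to a flat bundle in the oriented sense.
\end{proof}

The same classes show that the finiteness hypothesis in Corollary \ref{inj}(ii) cannot be dropped for non-compact manifolds.

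\begin{prop}\label{counter}
There is a non-compact $6$-manifold $M$, with two components, for which $H^*(\BDiff_c(M);\bZ)\to H^*(\BdDiff_c(M);\bZ)$ is not injective.
\end{prop}

\begin{proof}
A mapping telescope of circles gives a locally finite $2$-complex of type $K(\bQ,1)$. Let $N$ be an open regular neighborhood of it in $\bR^6$. Let $N_0$ be obtained from $N$ by removing the interior of a closed disk $D$.

Compactly supported diffeomorphisms act trivially on $H_1(N;\bZ)=\bQ$. Indeed, if $C\subset N$ is a compact submanifold of codimension zero, then $H_1(N,N\setminus\mathring C;\bZ)$ is finitely generated, so it receives no non-zero map from $\bQ$. Hence $H_1(N;\bZ)$ is carried by $N\setminus\mathring C$.

Fix a proper ray $\gamma$ starting in $D$. By the preceding paragraph, $\phi\mapsto[\phi\gamma-\gamma]$ is a homomorphism $\pi_0\Diff_c(N_0)\to\bQ$. It defines a map $\rho\colon\BDiff_c(N_0)\to K(\bQ,1)$. Pushing $D$ around $N$, using the standard framing of $\bR^6$, gives a map $N\to\BDiff_c(N_0)$. Its composite with $\rho$ is $\pm1$ on fundamental groups. So $\rho$ has a homotopy section.

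Choose a non-zero class $\xi$ in $H^2(K(\bQ,1);\bZ)=\Ext(\bQ,\bZ)$, which is a non-zero $\bQ$-vector space. For any space $A$ we have
\[
H^{i+2}(A\times K(\bQ,1),A;\bZ)\cong H^i(A;\Ext(\bQ,\bZ)),
\]
and this group is a direct summand of $H^{i+2}(A\times K(\bQ,1);\bZ)$. It follows that for $a\in H^i(A;\bZ)$, the product $a\times\xi$ vanishes exactly when the image of $a$ in $H^i(A;\bQ)$ does.

Now let $M=\bS^6\sqcup N_0$, so that $\Diff_c(M)=\Diff(\bS^6)\times\Diff_c(N_0)$. The class $a_4$ of $\bS^6$-bundles is rationally non-zero, by the proof of Theorem \ref{homog}. Since $\rho$ has a section, $a_4\times\rho^*\xi\neq0$. The pullback of this class to $\BdDiff_c(M)$ comes from $\eta^*a_4\times\xi$, which is zero by \eqref{bott}.
\end{proof}

\begin{thebibliography}{GRW23}

\bibitem[AB84]{AB84} M.~Atiyah and R.~Bott, \emph{The moment map and equivariant cohomology}, Topology 23 (1984).

\bibitem[BH72]{BH72} R.~Bott and J.~Heitsch, \emph{A remark on the integral cohomology of $B\Gamma_q$}, Topology 11 (1972).

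\bibitem[BK72]{BK72} A.~K.~Bousfield and D.~M.~Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math. 304, Springer, 1972.

\bibitem[BKK24]{BKK24} M.~Bustamante, M.~Krannich and A.~Kupers, \emph{Finiteness properties of automorphism spaces of manifolds with finite fundamental group}, Math. Ann. 388 (2024).

\bibitem[BLO07]{BLO07} C.~Broto, R.~Levi and B.~Oliver, \emph{Discrete models for the $p$-local homotopy theory of compact Lie groups and $p$-compact groups}, Geom. Topol. 11 (2007).

\bibitem[Bot70]{Bot70} R.~Bott, \emph{On a topological obstruction to integrability}, Proc. Sympos. Pure Math. 16, Amer. Math. Soc., 1970.

\bibitem[DDK77]{DDK77} E.~Dror, W.~G.~Dwyer and D.~M.~Kan, \emph{An arithmetic square for virtually nilpotent spaces}, Illinois J. Math. 21 (1977).

\bibitem[FM86]{FM86} E.~Friedlander and G.~Mislin, \emph{Locally finite approximation of Lie groups, I}, Invent. Math. 83 (1986).

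\bibitem[GRW23]{GRW23} S.~Galatius and O.~Randal-Williams, \emph{Algebraic independence of topological Pontryagin classes}, arXiv:2208.11507.

\bibitem[Hae71]{Hae71} A.~Haefliger, \emph{Homotopy and integrability}, Manifolds--Amsterdam 1970, Lecture Notes in Math. 197, Springer, 1971.

\bibitem[Hat83]{Hat83} A.~Hatcher, \emph{A proof of the Smale conjecture, $\mathrm{Diff}(S^3)\simeq O(4)$}, Ann. of Math. 117 (1983).

\bibitem[Ill83]{Ill83} S.~Illman, \emph{The equivariant triangulation theorem for actions of compact Lie groups}, Math. Ann. 262 (1983).

\bibitem[JMO92]{JMO92} S.~Jackowski, J.~McClure and B.~Oliver, \emph{Homotopy classification of self-maps of $BG$ via $G$-actions, I}, Ann. of Math. 135 (1992).

\bibitem[Kup19]{Kup19} A.~Kupers, \emph{Some finiteness results for groups of automorphisms of manifolds}, Geom. Topol. 23 (2019).

\bibitem[Mat73]{Mat73} J.~Mather, \emph{Integrability in codimension 1}, Comment. Math. Helv. 48 (1973).

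\bibitem[McD80]{McD80} D.~McDuff, \emph{The homology of some groups of diffeomorphisms}, Comment. Math. Helv. 55 (1980).

\bibitem[McD82]{McD82} D.~McDuff, \emph{Local homology of groups of volume preserving diffeomorphisms, I}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).

\bibitem[Mei21]{Mei21} G.~Meigniez, \emph{Quasicomplementary foliations and the Mather--Thurston theorem}, Geom. Topol. 25 (2021).

\bibitem[Mil83]{Mil83} J.~Milnor, \emph{On the homology of Lie groups made discrete}, Comment. Math. Helv. 58 (1983).

\bibitem[Mor84]{Mor84} S.~Morita, \emph{Nontriviality of the Gelfand--Fuchs characteristic classes of flat $S^1$-bundles}, Osaka J. Math. 21 (1984).

\bibitem[Mor87]{Mor87} S.~Morita, \emph{Characteristic classes of surface bundles}, Invent. Math. 90 (1987).

\bibitem[Nar16]{Nar16} S.~Nariman, \emph{On the moduli space of flat symplectic surface bundles}, arXiv:1612.00043.

\bibitem[Nar17a]{Nar17a} S.~Nariman, \emph{Homological stability and stable moduli of flat manifold bundles}, arXiv:1406.6416.

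\bibitem[Nar17b]{Nar17b} S.~Nariman, \emph{Stable homology of surface diffeomorphism groups made discrete}, arXiv:1506.00033.

\bibitem[Nar18a]{Nar18a} S.~Nariman, \emph{On powers of the Euler class for flat circle bundles}, arXiv:1610.00330.

\bibitem[Nar18b]{Nar18b} S.~Nariman, \emph{Braid groups and discrete diffeomorphisms of the punctured disk}, Math. Z. 288 (2018).

\bibitem[Nar23]{Nar23} S.~Nariman, \emph{On invariants of foliated sphere bundles}, arXiv:2308.16310.

\bibitem[Pri]{Pri} N.~Prigge, \emph{A note on invariants of foliated $3$-sphere bundles}, preprint.

\bibitem[Thu74]{Thu74} W.~Thurston, \emph{Foliations and groups of diffeomorphisms}, Bull. Amer. Math. Soc. 80 (1974).

\end{thebibliography}
\end{document}
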